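\documentclass[a4paper]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=22cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{df}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}

\newcommand{\II}{I\hspace{-0.1cm}I}
\newcommand{\dr}{\partial}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Rb}{\overline{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{Renormalized volume and the growth of torsion\\ in hyperbolic 3-manifolds}
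\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Along a cofinal tower of regular covers of a closed hyperbolic 3-manifold, the
torsion in the first homology is expected to grow exponentially with the
volume, at the rate $1/6\pi$. This rate is known to be an upper bound. We
construct such towers along which the growth is indeed exponential. First, for
every $\epsilon>0$ there is a closed hyperbolic 3-manifold with a cofinal
regular tower whose rate is at least $1/6\pi-\epsilon$, so that the constant in
the upper bound is optimal. Second, every closed hyperbolic 3-manifold has a
finite cover with a cofinal regular tower of positive rate. The constant is
obtained from the Schl\"afli formula at infinity of Krasnov and Schlenker,
which identifies the renormalized volume of a quasi-Fuchsian manifold with
$3\pi$ times the logarithm of a determinant. We show how to turn determinants
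of this kind into torsion.
\end{abstract}

\section{Introduction}

\paragraph{Torsion in finite covers.}

Let $M$ be a closed oriented hyperbolic 3-manifold, with fundamental group $G$.
The subject of this paper is the quantity
$$ \tor(M):=\log |H_1(M;\Z)_{\rm torsion}|~. $$
A {\it tower} over $M$ is a sequence of finite covers $M_j$ corresponding to
subgroups $G\supset G_1\supset G_2\supset\cdots$. It is {\it cofinal} if
$\bigcap G_j=\{1\}$, and {\it regular} if the $G_j$ are normal in $G$. In a
cofinal regular tower the injectivity radius tends to infinity, so that $M_j$
looks everywhere like $\HH^3$.

The $L^2$-torsion of $M$ is $-\vol(M)/6\pi$, see \cite{LS}. Conjectures of
Bergeron and Venkatesh \cite{BV}, L\"uck \cite{Luck} and L\^e \cite{Le}
accordingly predict, for suitable cofinal regular towers or for all of them,
that
\begin{equation}\label{conj}
\lim_{j\to\infty}\frac{\tor(M_j)}{\vol(M_j)}=\frac1{6\pi}~.
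\end{equation}
L\^e \cite{Le} proved that the upper limit is at most $1/6\pi$ for every
cofinal regular tower. In the other direction, the basic question has been
whether there is even one manifold, with one cofinal regular tower, for which
the upper limit is positive. To our knowledge no example was known, even with
$G$ replaced by an arbitrary finitely presented group; see \cite{ABFG} for the
general problem.

\paragraph{Earlier lower bounds.}

Exponential growth is known for strongly acyclic local systems on arithmetic
manifolds \cite{BV}. The proof uses a spectral gap, which is absent for trivial
coefficients. Sun \cite{Sun} showed that every finite abelian group is a
summand of the first homology of some finite cover of $M$. The results of Liu
\cite{Liu2} and Hadari \cite{Hadari} on homological eigenvalues give
exponential growth in the cyclic covers of a finite cover, but these towers are
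not cofinal. The closest result is another theorem of Liu \cite{Liu1}: every
$M$ has a cofinal tower with exponential growth of torsion. His towers are not
regular in general, and without regularity, cofinality controls the injectivity
radius at one base point only.

\paragraph{Main results.}

We answer the question above, at a rate arbitrarily close to the conjectured
one. Let $v=2.0298\ldots$ be the volume of the figure-eight knot complement.

\begin{thm}\label{tm:sharp}
There are closed hyperbolic 3-manifolds $M(k)$, $k\geq 1$, with
$\vol(M(k))\leq kv+o(k)$, such that each $M(k)$ has a cofinal regular tower
$(M_j)$ with
$$ \liminf_{j\to\infty}\frac{\tor(M_j)}{\deg(M_j\to M(k))}\geq
\frac{kv}{6\pi}-\log(2e)~. $$
In particular, for every $\epsilon>0$ some closed hyperbolic 3-manifold has a
cofinal regular tower with
$$ \liminf_{j\to\infty} \frac{\tor(M_j)}{\vol(M_j)}\geq \frac1{6\pi}-\epsilon~. $$
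\end{thm}

The first bound is positive as soon as $k\geq 16$. The second shows that the
constant in L\^e's inequality cannot be lowered. Together with that inequality,
it also yields closed hyperbolic 3-manifolds whose injectivity radius tends to
infinity and for which $\tor/\vol$ tends to $1/6\pi$. If one gives up the value
of the constant, the method applies to every manifold.

\begin{thm}\label{tm:all}
Every closed hyperbolic 3-manifold has a finite cover over which there is a
cofinal regular tower $(M_j)$ with $\liminf \tor(M_j)/\vol(M_j)>0$.
\end{thm}

\paragraph{The renormalized volume as a determinant.}

Krasnov and Schlenker \cite{KS} described the renormalized volume $V_R$ through
the fundamental forms at infinity. They proved a Schl\"afli formula according
to which its differential is a Schwarzian derivative. This Schwarzian is also
the difference, on the diagonal, between the second derivatives of two Green
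functions. In section 3 we deduce that
\begin{equation}\label{intro-det}
V_R(X,Y)=3\pi\,\tr\log\frac{1+q_X^{-1}q_Y}{2}~,
\end{equation}
where $q_X,q_Y$ are the Hodge inner products which the two conformal structures
at infinity define on the $L^2$-cohomology of the universal cover of the
surface. A large volume thus forces a large distortion of homology. This is
where the constant in Theorem \ref{tm:sharp} comes from. For Theorem
\ref{tm:all} a crude estimate of the relevant determinant is enough.

\paragraph{From determinants to torsion.}

The difficulty in (\ref{conj}) is that a few very small eigenvalues can ruin a
determinant in a finite cover. A determinant of the form $\det(1+J^*J)$, like
the one in (\ref{intro-det}), is not exposed to this. We get from one kind to
the other in three steps.
\begin{enumerate}
\item Jensen's inequality bounds the torsion in cyclic covers by an extreme
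  coefficient of an Alexander polynomial. We arrange that this coefficient has
  a factor defined over a malnormal free subgroup $H\subset G$.
\item Finite index subgroups of $H$ have many characters, so that in a further
  abelian cover this factor dominates all the principal minors of a certain
  matrix. An inequality of Gurvits, combined with the symmetry under the deck
  group, shows that one of these minors is nearly as large as
  $\det(1+J^*J)^{1/2}$.
\item Wise's malnormal special quotient theorem extends the resulting finite
  quotient of $H$ to $G$.
\end{enumerate}
Section 4 contains the last two steps. The first one is carried out in section
5 for the manifolds $M(k)$, and in section 6 in general.

\paragraph{Related ideas.}

Formula (\ref{intro-det}) is an equivariant counterpart of the identity of
Takhtajan and Teo \cite{TT} between the universal Liouville action and the
Grunsky determinant, and the variation of such determinants goes back to
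Schiffer. The consequence that we draw from it, Proposition \ref{pr:fox}, could
also be derived from \cite{LS}. Extreme coefficients of Alexander invariants
are related to the manifold cut along a surface in \cite{FK,BFH}. Their
relation to the closed orbits on a face of the cone of homology directions is
central in \cite{Liu2}, see also \cite{Hadari}. Determinants with random signs
or phases are familiar from the work of Godsil and Gutman on matchings.

\paragraph{What remains open.}

We do not prove (\ref{conj}) for any fixed manifold. Our towers are built for
the purpose, and we obtain nothing about congruence towers. In Theorem
\ref{tm:all} the rate is not explicit, and the tower is regular over a finite
cover of the given manifold rather than over the manifold itself.

\section{Preliminaries}

This section records the known results on which the proofs rely. All manifolds
are oriented.

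\paragraph{Mahler measure.}

For a non-zero rational function $P$ of one or several variables, $m(P)$ is the
mean of $\log|P|$ over the unit torus. If $P$ is a polynomial in one of the
variables $t$, and $P|_{t=0}\neq0$, Jensen's inequality gives
\begin{equation}\label{jensen}
m(P)\geq m(P|_{t=0})~.
\end{equation}
So $m(P)\geq0$ for a Laurent polynomial with integer coefficients. Since
$m(a+bt)=\log\max(|a|,|b|)$, induction on the number of variables shows that a
polynomial of degree at most one in each variable satisfies $m(P)\geq\log|c|$
for each of its coefficients $c$. We also use Boyd's theorem \cite{Boyd}:
\begin{equation}\label{boyd}
\lim_{K\to\infty}m(P(u,u^K))=m(P(u,t))~.
\end{equation}

\paragraph{Twisted torsion and cyclic covers.}

Let $M$ be a compact manifold and $\alpha\in H^1(M;\Z)$. Let $\pi_1M\to Q$ be a
homomorphism to a finite group, and $\rho$ the regular representation of $Q$.
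Then $g\in\pi_1M$ acts on $\Z[Q][u^{\pm1}]$ by $u^{\alpha(g)}\rho(g)$. Let
$\Delta_i\in\Z[u^{\pm1}]$ be the order of the $i$-th homology module with these
coefficients. We call $M$ {\it acyclic} for $(\rho,\alpha)$ if all the
$\Delta_i$ are non-zero. The Reidemeister torsion is then, up to $\pm u^j$,
$$ \tau(M;\rho,\alpha)=\prod_i\Delta_i^{(-1)^{i+1}}~. $$
The same definitions apply to pairs, and torsion is multiplicative in exact
sequences \cite{Turaev}.

\begin{lemma}\label{lm:cyclic}
Let $M$ be a closed 3-manifold with group $G$, and let $Q=G/G'$ be a finite
quotient. Suppose that $M$ is acyclic for $(\rho,\alpha)$. For every
$\epsilon>0$ there is a finite index subgroup $G''\subset G'$, normal in $G$,
whose cover $M''$ satisfies
$$ \tor(M'')\geq [G':G'']\,\big(m(\tau(M;\rho,\alpha))-\epsilon\big)~. $$
\end{lemma}

\begin{proof}
The subgroups $\{g\in G':\alpha(g)\in r\,\alpha(G')\}$ are normal in $G$ and of
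index $r$ in $G'$. For the corresponding cyclic covers, $\tor/r$ converges to
$m(\Delta_1)$, see \cite{SW,Le0}. Since $\Delta_3=1$, we have
$m(\Delta_1)=m(\tau)+m(\Delta_0)+m(\Delta_2)\geq m(\tau)$.
\end{proof}

\paragraph{Cutting along a surface.}

Let $S$ be a closed connected non-separating surface in a closed 3-manifold
$M$, with dual class $\eta$. Let $M_S$ be $M$ cut along $S$, with boundary
$S_-\cup S_+$, and let $\theta\in H^1(M;\Z)$ be non-zero on $S$. Take homology
with coefficients in $\Q(u)[Q]$, twisted by $(\rho,\theta)$. Then $H_*(S)$ is
concentrated in degree one, where it has dimension $|Q|\,|\chi(S)|$. Let
$i_\pm:H_*(S)\to H_*(M_S)$ be induced by the two inclusions.

The class $\eta$ vanishes on $M_S$. By the Mayer--Vietoris sequence, $M$ is
therefore acyclic for $(\rho,\theta+K\eta)$ exactly when $i_--u^Ki_+$ is an
isomorphism. In that case, bases being fixed,
\begin{equation}\label{cut1}
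\tau(M;\rho,\theta+K\eta)=c(u)\det(i_--u^Ki_+)~,
\end{equation}
with $c(u)$ independent of $K$. If the pair $(M_S,S_-)$ is acyclic, this reads
\begin{equation}\label{cut2}
\tau(M;\rho,\theta+K\eta)=\tau(M_S,S_-;\rho,\theta)\,\det(1-u^Ki_-^{-1}i_+)~.
\end{equation}

\paragraph{Fibered cones.}

Let $M$ be closed, hyperbolic and fibered over the circle. Let $\|\cdot\|$ be
the Thurston norm and ${\bf e}$ the Euler class of the fibration, with the sign
making it positive on the fiber. Then ${\bf e}\leq\|\cdot\|$, and equality
defines a rational polyhedral cone, the {\it closed fibered cone}. The integral
classes in its interior are fibered, and those on its boundary are not
\cite{Thurston}. The cone consists of the classes which are non-negative on the
closed orbits of the pseudo-Anosov suspension flow, and its interior integral
classes are dual to cross sections of that flow \cite[Expos\'e 14]{FLP}. Define
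the degree of a Laurent polynomial as the difference of its extreme exponents,
and extend this additively to rational functions. For a fibered class $\alpha$,
$M$ is acyclic and $\deg\tau(M;\rho,\alpha)=|Q|\,\|\alpha\|$, see \cite{FK}.

Call a closed connected embedded surface $S$ {\it calibrated} if
${\bf e}(S)=-\chi(S)>0$. It is then norm-minimizing, and its class lies in the
closed fibered cone. The inequalities ${\bf e}(S)\leq\|[S]\|\leq|\chi(S)|$ show
that every component of a norm-minimizing surface with class in that cone is
calibrated, once spheres and tori are discarded. In a finite cover, every
component of the preimage of a calibrated surface is calibrated.

\paragraph{Finite covers.}

We use the following consequences of the work of Agol and Wise.

\begin{thm}\label{tm:AW}
Let $M$ be a closed hyperbolic 3-manifold, with group $G$.
\begin{enumerate}
\item Every quasiconvex subgroup of $G$ is a retract of a finite index
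  subgroup. Quasiconvex subgroups, and double cosets of two of them, are closed
  in the profinite topology \cite{Agol2,HW,Minasyan}.
\item $M$ has a fibered finite cover with $b_1\geq2$. Every non-zero class in
  $H^1(M;\Z)$ lifts, in some finite cover, to a class in a closed fibered cone
  \cite{Agol1,Agol2}.
\item Let $H\subset G$ be malnormal and quasiconvex. There is a finite index
  subgroup $\dot H\subset H$ such that every finite index normal subgroup of
  $H$ contained in $\dot H$ is the intersection of $H$ with a finite index
  normal subgroup of $G$.
\end{enumerate}
\end{thm}

For the last point, let $L$ be such a subgroup of $H$. For a suitable $\dot H$,
the group $G/\langle\!\langle L\rangle\!\rangle$ is virtually special by the
malnormal special quotient theorem \cite{Wise,AGM}, and $H/L$ injects into it
\cite{Osin}. As it is residually finite, it has a finite quotient into which
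$H/L$ injects.

\paragraph{Traces.}

For a group $\Gamma$, let $\tr_\Gamma$ be the von Neumann trace
\cite{Luckbook}. If $\Gamma$ is finite, it is the ordinary trace in the regular
representation divided by $|\Gamma|$. Let $A$ be a matrix over $\R[\Gamma]$,
and let $\Gamma_j$ be quotients of $\Gamma$ in which each non-trivial element
eventually survives. Approximating $\log(1+x)$ by polynomials on a bounded
interval shows that
\begin{equation}\label{approx}
\tr_{\Gamma_j}\log(1+A^*A)\longrightarrow\tr_\Gamma\log(1+A^*A)~.
\end{equation}

Let $q,q'$ be equivalent invariant inner products on a finitely generated
Hilbert $\Gamma$-module. We write $q^{-1}q'$ for the positive operator
representing $q'$ with respect to $q$, and set
$$ d(q,q'):=\tr_\Gamma\log^+(q^{-1}q')~. $$
This satisfies the triangle inequality, by the multiplicative inequality for
singular values \cite{FKo}. By the min-max principle it does not increase when
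both inner products are restricted to a submodule, or pushed to a quotient.

\section{The renormalized volume as a determinant}

In this section we prove (\ref{intro-det}), and translate it into an estimate
on a matrix over the group ring of a free group.

\paragraph{The Schl\"afli formula.}

Let $S$ be a closed surface of genus at least $2$, and $\Gamma=\pi_1S$. Two
points $X,Y$ of its Teichm\"uller space $\cT_S$ determine a quasi-Fuchsian
action of $\Gamma$, with limit set $\Lambda$ and with domains
$\Omega_-,\Omega_+$ covering $\overline X$ and $Y$. Let $V_R(X,Y)$ be the
$W$-volume of \cite{KS} for the hyperbolic metric at infinity, shifted by a
constant so that it vanishes for $X=Y$. When $Y$ varies, by
\cite[sections 6 and 8]{KS},
$$ \delta V_R=-\frac14\int_Y\langle\delta I^*,\II_0^*\rangle\,da^*~,\qquad
\II_0^*=\re(\cS(h)\,dz^2)~, $$
where $h$ maps $\Omega_+$ conformally onto the unit disk and $\cS$ is the
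Schwarzian derivative. Write $I^*=e^\phi|dz|^2$. For the variation given by a
Beltrami differential $\mu$, the traceless part of $\delta I^*$ is
$2e^\phi\re(\bar\mu\,dz^2)$. So, with $dA$ the Euclidean area form,
\begin{equation}\label{schlafli}
\delta V_R=-\re\int_Y\mu\,\cS(h)\,dA~.
\end{equation}

The renormalized volume is within a constant, depending on $S$, of the volume
of the convex core \cite{Schlenker}; see \cite{survey} for a survey. It follows
from \cite{KM} that, for $\psi$ pseudo-Anosov with mapping torus $T_\psi$,
\begin{equation}\label{km}
\lim_{j\to\infty}\frac1jV_R(X,\psi^jX)=\vol(T_\psi)~.
\end{equation}

\paragraph{Hodge norms.}

Let $\cH$ be the first real $L^2$-cohomology of the universal cover of $S$. A
point $X\in\cT_S$ defines an inner product $q_X$ on $\cH$, the energy of the
harmonic representative.

\begin{thm}\label{tm:det}
For all $X,Y\in\cT_S$ we have
$V_R(X,Y)=3\pi\tr_\Gamma\log\big((1+q_X^{-1}q_Y)/2\big)$. In particular
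$d(q_X,q_Y)\geq V_R(X,Y)/3\pi$.
\end{thm}

\begin{proof}
Both sides of the identity vanish for $X=Y$, so we compare their variations in
$Y$. The variation of the trace is $\tr_\Gamma((q_X+q_Y)^{-1}\delta q_Y)$.

Let $\cD$ be the space of real functions of finite Dirichlet energy on the
sphere, modulo constants. Let $\cD_\pm$ be the closure of the smooth functions
with compact support in $\Omega_\pm$. In the Fuchsian case both
$\cD/(\cD_+\oplus\cD_-)$ and $\cH$ are the space of boundary values
$H^{1/2}(S^1)/\R$. Quasiconformal maps preserve the finiteness of the energy,
so this identification persists for all $X,Y$. Thus $\cH$ is the orthogonal
complement of $\cD_+\oplus\cD_-$ in $\cD$, which consists of functions harmonic
off $\Lambda$. As $\Lambda$ has zero area, the energy of such a function $a$ is
$q_X(a)+q_Y(a)$.

For the conformal structure $|dz+\mu\,d\bar z|^2$, the energy density of $a$ is
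$4|a_z-\bar\mu a_{\bar z}|^2(1-|\mu|^2)^{-1}dA$. Since harmonic
representatives minimize the energy,
$$ \delta q_Y(a)=-8\re\int_{\Omega_+}\mu\,a_z^2\,dA~. $$
The $\Gamma$-trace is the integral of the local trace over a fundamental
domain. So, if $(a_i)$ is an orthonormal basis of $\cH$ for $q_X+q_Y$,
\begin{equation}\label{loctrace}
\tr_\Gamma((q_X+q_Y)^{-1}\delta q_Y)=-8\re\int_Y\mu\sum_i(\dr_za_i)^2\,dA~.
\end{equation}

The reproducing kernels of $\cD$ and of $\cD_+$ are the Green functions
$$ -\frac1{2\pi}\log|z-z'|~,\qquad
-\frac1{2\pi}\log\left|\frac{h(z)-h(z')}{1-h(z)\overline{h(z')}}\right|~. $$
On $\Omega_+\times\Omega_+$ the kernel of $\cH$ is their difference, up to
functions of one of the two variables. Applying $\dr_z\dr_{z'}$, we get
$$ \sum_i\dr_za_i(z)\,\dr_{z'}a_i(z')=\frac1{4\pi}
\left(\frac{h'(z)h'(z')}{(h(z)-h(z'))^2}-\frac1{(z-z')^2}\right)~, $$
which equals $\cS(h)/24\pi$ on the diagonal. By (\ref{schlafli}), the
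right-hand side of (\ref{loctrace}) is therefore $\delta V_R/3\pi$. The last
statement follows from $(1+x)/2\leq\max(1,x)$.
\end{proof}

\paragraph{Fox matrices.}

For a square matrix $A$ and positive weights $w=(w_i)$, let $A_w$ be the matrix
with entries $A_{ij}\sqrt{w_j/w_i}$.

Let $\Sigma$ be a torus with one boundary component. Its fundamental group $F$,
based on the boundary, is free on two generators $x_1,x_2$. Let $f$ be a
homeomorphism of $\Sigma$, equal to the identity near $\dr\Sigma$, which acts
on homology by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Its
mapping torus is the figure-eight knot exterior. Let $J^{(k)}$ be the matrix of
Fox derivatives $\dr f^k(x_i)/\dr x_j\in\Z[F]$. For $k\geq1$ its entries are
non-zero, because their augmentations are.

\begin{prop}\label{pr:fox}
For $J=J^{(k)}$ and all weights $w$, we have
$\tr_F\log(1+J_w^*J_w)\geq kv/3\pi$.
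\end{prop}

\begin{proof}
Cap off $\Sigma$ by a disk with a cone point of order $p$, and let $\Gamma_p$
be the group of the resulting closed orbifold. Each non-trivial element of $F$
survives in $\Gamma_p$ for large $p$. The map $f$ extends to the orbifold, and
the volume $v_p$ of its mapping torus tends to $v$, by Thurston's Dehn filling
theorem. By (\ref{approx}), it is enough to prove the inequality with
$\Gamma_p$ and $v_p$ in place of $F$ and $v$. Theorem \ref{tm:det} and
(\ref{km}) hold for $\Gamma_p$: one passes to a characteristic torsion-free
subgroup of finite index, which multiplies traces and volumes by the index.

The Cayley graph of $\Gamma_p$ is the 1-skeleton of a cell decomposition of the
plane. By the $L^2$ de Rham theorem \cite{Luckbook}, $\cH$ is the quotient of
the cocycles by the coboundaries in $C^1=\ell^2(\Gamma_p)^2$. The lift of $f^k$
fixing the base point acts on $C^1$ by an invertible operator $\Psi$, which
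preserves both subspaces. This operator is $J$ followed by the permutation of
$\Gamma_p$ given by $f^k$. Let $q$ be the inner product on $C^1$ with weights
$1/w_i$, and let $\bar q$ be the inner product induced on $\cH$. Then
$$ \tr_{\Gamma_p}\log(1+J_w^*J_w)\geq d(q,\Psi^*q)\geq d(\bar q,\Psi^*\bar q)~, $$
where $\Psi^*$ denotes the pull-back of inner products. This pull-back
preserves $d$, and it sends $q_X$ to $q_{f^kX}$. The triangle inequality and
Theorem \ref{tm:det} give, for all $j\geq1$,
$$ j\,d(\bar q,\Psi^*\bar q)+d(q_X,\bar q)+d(\bar q,q_X)\geq
d(q_X,q_{f^{kj}X})\geq\frac1{3\pi}V_R(X,f^{kj}X)~. $$
It remains to divide by $j$ and to apply (\ref{km}).
\end{proof}

\section{From determinants to torsion}

Throughout this section $F$ is any finitely generated free group, and $H$ is
its free product with the free group on $y_1,\dots,y_n$. We set
${\bf y}=\diag(y_1,\dots,y_n)$. We fix an $n\times n$ matrix $J$ over $\Z[F]$
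whose off-diagonal entries are non-zero, and define
$$ \kappa(J):=\frac12\inf_w\tr_F\log(1+J_w^*J_w)-\frac n2\log(2e)~. $$
Given a homomorphism from $H$ to a finite group $Q$, with kernel $L$, let
$$ \lambda(L):=\frac1{|Q|}\,m\big(\det(\rho(J)-u\rho({\bf y}))\big)~. $$
The determinant has leading coefficient $\pm1$, so it is not zero. The number
$\lambda(L)$ depends on $L$ only, since $\rho$ restricts to a multiple of the
regular representation of $H/L$.

\paragraph{Large minors.}

\begin{lemma}\label{lm:minor}
A real $\nu\times\nu$ matrix $A$ has a principal minor, possibly the empty one,
whose square is at least $(2e)^{-\nu}\inf_w\det(1+A_w^*A_w)$. The function
$\log\det(1+A_w^*A_w)$ is convex in the variables $\log w_i$.
\end{lemma}

\begin{proof}
Let $(e_i)$ be the standard basis, let $a_i$ be the columns of $A$, and set
$$ p(w):=\det\sum_iw_i(e_ie_i^*+a_ia_i^*)=w_1\cdots w_\nu\,\det(1+A_w^*A_w)~. $$
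By the Cauchy--Binet formula $p$ has non-negative coefficients, which gives the
convexity. The same formula shows that the coefficient of $w_1\cdots w_\nu$ is
the sum of the squares of the $2^\nu$ principal minors. Gurvits
\cite{Gurvits} proved that, for the determinant $p$ of any linear combination
of $\nu$ positive semi-definite matrices of size $\nu$, this coefficient is at
least
$$ \frac{\nu!}{\nu^\nu}\,\inf_w\frac{p(w)}{w_1\cdots w_\nu}~. $$
The result follows since $\nu!/\nu^\nu\geq e^{-\nu}$.
\end{proof}

\paragraph{Good finite quotients of $H$.}

\begin{prop}\label{pr:good}
For every $\epsilon>0$, every finite index subgroup of $H$ contains a finite
index normal subgroup $L$ of $H$ with $\lambda(L)\geq\kappa(J)-\epsilon$.
\end{prop}

\begin{proof}
Let $H'$ run through a decreasing sequence of finite index normal subgroups of
$H$, contained in the given subgroup and with trivial intersection. Let $\rho$
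be the regular representation of $Q=H/H'$, and let
$A=\rho({\bf y})^{-1}\rho(J)$. This matrix has size $n|Q|$.

We first find a large minor of $A$. The matrix $A$ commutes with the action of
$Q$ by translations on the other side, which is transitive on each of the $n$
blocks of coordinates. By convexity, the infimum in Lemma \ref{lm:minor} can be
restricted to weights which are constant on each block. Such weights commute
with the orthogonal matrix $\rho({\bf y})$, so that
$$ \frac1{|Q|}\log\det(1+A_w^*A_w)=\tr_Q\log(1+J_w^*J_w)~. $$
These are convex functions of $\log w\in\R^n/\R(1,\dots,1)$. By (\ref{approx})
they converge pointwise to $\tr_F\log(1+J_w^*J_w)$. The limit is proper, since
it is at least $\tr_F\log(1+(w_j/w_i)J_{ij}^*J_{ij})$ for all $i\neq j$. Hence
the infima converge too. We can thus fix $H'$ so that $A$ has a principal minor
of absolute value at least $\exp(|Q|(\kappa(J)-\epsilon/2))$.

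Let $Z$ be a diagonal matrix of $n|Q|$ independent variables. The polynomial
$\det(A-Z)$ has degree one in each of them, and its coefficients are, up to
sign, the principal minors of $A$. So
\begin{equation}\label{mz}
m(\det(A-Z))\geq|Q|\,(\kappa(J)-\epsilon/2)~.
\end{equation}

Now view $H'$ as the fundamental group of the Cayley graph of $Q$, for a basis
of $F$ together with the $y_i$. Let $L_r\subset H'$ consist of the loops whose
algebraic number of passages through each edge labeled by one of the $y_i$ is
divisible by $r$. This is a finite index normal subgroup of $H$, and $H'/L_r$
is abelian. Assigning an $r$-th root of unity to each of these $n|Q|$ edges
defines a character of $H'/L_r$, and every character arises from the same
number of assignments.

The regular representation of $H/L_r$ is the sum of the representations induced
from these characters. In such an induced representation, $J$ acts by $\rho(J)$
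and ${\bf y}$ acts by $\rho({\bf y})Z$, where the entries of $Z$ are the
assigned roots of unity. Therefore $|Q|\lambda(L_r)$ is the average, over all
these $Z$, of the Mahler measure in $u$ of $\det(A-uZ)$. That Mahler measure is
the sum of $\log^+|\cdot|$ over the eigenvalues of $Z^{-1}A$, so it is
continuous in $Z$ on the unit torus. As $r\to\infty$ the average tends to the
integral over the torus, which is $m(\det(A-Z))$. By (\ref{mz}), we can take
$L=L_r$ with $r$ large.
\end{proof}

\paragraph{Construction of the towers.}

\begin{df}
Let $M$ be a closed hyperbolic 3-manifold, with group $G$. We say that $(H,J)$
is \emph{isolated} in $M$ if $H$ is embedded in $G$ as a malnormal quasiconvex
subgroup and if, for every finite quotient $Q=G/G'$,
$$ \sup_\alpha\, m(\tau(M;\rho,\alpha))\geq|Q|\,\lambda(H\cap G')~. $$
The supremum is over the classes $\alpha\in H^1(M;\Z)$ for which $M$ is
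acyclic.
\end{df}

\begin{prop}\label{pr:tower}
If $(H,J)$ is isolated in $M$, then $M$ has a cofinal regular tower with
$\liminf\tor(M_j)/[G:G_j]\geq\kappa(J)$.
\end{prop}

\begin{proof}
Choose finite index normal subgroups $U_j$ of $G$ with trivial intersection.
Set $G_0=G$, and suppose that $G_{j-1}$ has been constructed. Proposition
\ref{pr:good} gives a finite index normal subgroup $L$ of $H$, contained in
$\dot H\cap G_{j-1}\cap U_j$, with $\lambda(L)\geq\kappa(J)-1/j$. By Theorem
\ref{tm:AW}(3) there is a finite index normal subgroup $G'$ of $G$ with
$H\cap G'=L$. We replace $G'$ by $G'\cap G_{j-1}\cap U_j$, which does not
change $H\cap G'$. There is then a class $\alpha$ with
$$ m(\tau(M;\rho,\alpha))\geq[G:G']\,(\kappa(J)-2/j)~. $$
Lemma \ref{lm:cyclic} provides a finite index subgroup $G_j\subset G'$, normal
in $G$, with $\tor(M_j)\geq[G:G_j](\kappa(J)-3/j)$.
\end{proof}

\section{Manifolds with almost maximal growth}

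We return to the surface $\Sigma$ and to the matrix $J=J^{(k)}$ of section 3,
so that $n=2$. By Proposition \ref{pr:fox},
\begin{equation}\label{kappa}
\kappa(J^{(k)})\geq\frac{kv}{6\pi}-\log(2e)~.
\end{equation}
Our aim is a closed manifold of volume about $kv$ in which this matrix is
isolated.

\paragraph{A handlebody.}

Write $\Sigma$ as a disk $D$ with two bands $B_1,B_2$, whose cores represent
$x_1,x_2$. Each band has two {\it ends}, on $\dr D$, and two {\it sides}, on
$\dr\Sigma$. Let $\beta$ be a small arc in the interior of $\dr D\cap\dr\Sigma$,
containing the base point.

Let $N$ be obtained from $\Sigma\times[0,1]$ by attaching the 1-handles
$B_i\times[1,2]$, with $(b,1)$ glued to $(f^k(b),1)$ and $(b,2)$ glued to
$(b,0)$. It is a handlebody of genus $4$. Its boundary is the union of two
surfaces $R_-,R_+$ with common boundary:
\begin{itemize}
\item $R_-$ is the disk
  $(D\times\{0\})\cup(\beta\times[0,1])\cup(f^k(D)\times\{1\})$, together with
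  the four strips $(\mbox{end})\times[1,2]$;
\item $R_+$ is the disk $\overline{\dr\Sigma\setminus\beta}\times[0,1]$,
  together with the four strips $(\mbox{side})\times[1,2]$.
\end{itemize}
Both are connected, with Euler characteristic $-3$. Let $y_i,y_i'$ be the loops
in $R_-$ running through the strips over the initial and the terminal end of
$B_i$. Then $\pi_1N=F*\langle y_1,y_2\rangle=H$.

\begin{lemma}\label{lm:N}
The pair $(N,R_-)$ has the simple homotopy type of a relative complex with two
1-cells and two 2-cells, with boundary matrix $J-{\bf y}$. The surfaces $R_\pm$
are $\pi_1$-injective in $N$.
\end{lemma}

\begin{proof}
Relative to the disk in $R_-$, the product $\Sigma\times[0,1]$ contributes the
1-cells $x_1,x_2$. The handle $B_i\times[1,2]$ contributes a 2-cell, attached
along $f^k(x_i)\,y_i'\,x_i^{-1}y_i^{-1}$. The Fox derivative of this relator
with respect to $x_j$ is $J_{ij}-y_i\delta_{ij}$.

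Each group $\pi_1R_\pm$ is free on its four strips. The two strips on the
$i$-th handle map to elements $ay_ib$ and $a'y_ib'$, with $a,b,a',b'\in F$. We
claim that $a\neq a'$ and $b\neq b'$. For $R_-$ this follows from
$y_i'=f^k(x_i)^{-1}y_ix_i$. For $R_+$, the elements $b,b'$ differ by the loop
made of the cocore of $B_i$ and of an arc of $\dr\Sigma\setminus\beta$. This
loop meets $x_i$ once, so it is non-trivial. The elements $a,a'$ differ by its
image under $f^k$. It follows that no letter $y_i^{\pm1}$ cancels in the image
of a reduced word in the strips.
\end{proof}

\paragraph{The complementary piece.}

The rest of the manifold has to be acylindrical, so that $H$ is malnormal. It
also has to remain acyclic in all finite covers.

\begin{lemma}\label{lm:P}
There is a compact connected hyperbolic 3-manifold $P$, whose boundary consists
of two totally geodesic surfaces $\dr_\pm P$ of the same genus $g\geq5$, and a
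class $\theta_P\in H^1(P;\Z)$, such that:
\begin{enumerate}
\item on both boundary components, $\theta_P$ is $a$ times a primitive class,
  for the same $a\geq1$;
\item $(P,\dr_-P)$ is acyclic for $(\rho,\theta_P)$, for every homomorphism
  from $\pi_1P$ to a finite group.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a closed hyperbolic 3-manifold containing an embedded totally geodesic
surface $S$ of genus $5$, for instance the double of one of the manifolds of
\cite{PZ}. By Theorem \ref{tm:AW}(1), $S$ lifts to a finite cover which
retracts onto it. There, every surface homologous to $S$ maps to $S$ with
degree one, so $S$ is norm-minimizing. By Theorem \ref{tm:AW}(2), its preimage
in a further finite cover $M_0$ has its class in a closed fibered cone. This
preimage is still norm-minimizing \cite{Gabai}, so its components are
calibrated.

From now on $S$ denotes one of these components. Let $\eta$ be its dual class,
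and let $\theta$ be an integral class in the interior of the cone. Then
$\theta$ is non-zero on $S$: otherwise the Fuchsian group $\pi_1S$ would have
finite index in a fiber group, whose limit set is the whole sphere. Let $P$ be
$M_0$ cut along $S$, and let $\theta_P$ be the restriction of $\theta$. The
first point is clear.

Let $Q$ be a finite quotient of $\pi_1M_0$. For $K\geq0$ the class
$\theta+K\eta$ is fibered, so the left-hand side of (\ref{cut1}) has degree
$$ |Q|\,\|\theta+K\eta\|=K\,|Q|\,|\chi(S)|+O(1)~. $$
Hence the extreme exponents of $t$ in $\det(i_--ti_+)$ differ by
$|Q|\,|\chi(S)|$, which is the size of the matrix. Both $i_-$ and $i_+$ are
therefore isomorphisms, and $(P,\dr_-P)$ is acyclic.

Finally, the finite index subgroups of $\pi_1P$ are separable in $\pi_1M_0$. So
any homomorphism from $\pi_1P$ to a finite group factors through the image of
$\pi_1P$ in some such $Q$. Its regular representation is then a summand of a
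multiple of that of $Q$, and acyclicity passes to summands.
\end{proof}

\paragraph{The manifolds $M(k)$.}

The surface $R_-$ has $b\leq5$ boundary components. Let $T$ be a connected
surface with $b$ boundary components and genus $g-(3+b)/2\geq1$. Attach
$T\times[-1,1]$ to $N$, by gluing $\dr T\times[-1,1]$ to a neighborhood of
$\dr R_-$ in $\dr N$ with $T\times\{\pm1\}$ next to $R_\pm$. We get a manifold
$\Nb$ bounded by two closed surfaces $\Rb_\pm=R_\pm\cup T$ of genus $g$.

Let $\theta_N$ be the class on $N$ which is $0$ on the $x_i$ and $1$ on the
$y_i$. Its values on the components of $\dr R_-$ add up to zero, so it extends
to $\Nb$. It is primitive on $\Rb_\pm$, since it takes the value $1$ on the
strips. The mapping class group acts transitively on primitive classes. So we
can glue $\Rb_+$ to $\dr_-P$, and $\dr_+P$ to $\Rb_-$, in such a way that
$a\theta_N$ and $\theta_P$ are the restrictions of a class $\theta$ on the
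resulting closed manifold $M(k)$.

Changing $k$ amounts to cutting $N$ along $\Sigma\times\{1/2\}$ and regluing by
a power of $f$. This affects neither $\dr N$ nor the restriction of $\theta_N$
to it. We use the same $T$, the same $P$ and the same gluing maps for all $k$.

\begin{lemma}\label{lm:hyp}
The manifold $M(k)$ is hyperbolic, and $H$ is a malnormal quasiconvex subgroup
of its fundamental group.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:N} the components of $\dr R_-$ are non-trivial in $H$. So
$\pi_1\Nb$ is a graph of groups with vertex groups $H$ and $\pi_1T$. The map
$\pi_1\Rb_\pm\to\pi_1\Nb$ is injective on vertex groups, and bijective on edges
and on edge groups, hence injective. Thus $\pi_1M(k)$ is in turn a graph of
groups with vertex groups $\pi_1\Nb$ and $\pi_1P$. The manifold $M(k)$ is
Haken, being glued from irreducible pieces along incompressible surfaces.

In the first Bass--Serre tree, two distinct edges at a vertex of type $T$ have
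trivial common stabilizer, since $T$ carries a hyperbolic metric with geodesic
boundary. The same holds in the second tree at the vertices of type $P$. Both
trees are bipartite. So $H$ is malnormal in $\pi_1\Nb$, which is malnormal in
$\pi_1M(k)$. Moreover, non-trivial elements have bounded fixed sets in both
trees.

A group $\Z^2$ acting on a tree contains a non-trivial elliptic element, and
preserves its fixed set. Here it would therefore fix a vertex. But $H$,
$\pi_1T$ and $\pi_1P$ contain no $\Z^2$. So $M(k)$ is atoroidal, and it is
hyperbolic by Thurston's theorem. By tameness and the covering theorem
\cite{CG,Canary}, a finitely generated subgroup is either quasiconvex or a
virtual fiber group. Since $H$ is free, it is quasiconvex.
\end{proof}

\begin{lemma}\label{lm:isol}
The pair $(H,J^{(k)})$ is isolated in $M(k)$.
\end{lemma}

\begin{proof}
Fix a finite quotient $Q=G/G'$ of $G=\pi_1M(k)$, and cut $M=M(k)$ along
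$S=\Rb_-$, so that $M_S=\Nb\cup P$. The product $T\times[-1,1]$ does not
contribute to the relative chain complex. By Lemmas \ref{lm:N} and \ref{lm:P},
the pair $(M_S,S_-)$ is acyclic and
$$ \tau(M_S,S_-;\rho,\theta)=\det(\rho(J)-u^a\rho({\bf y}))\;
\tau(P,\dr_-P;\rho,\theta_P)~. $$
The manifold $P$ is built on $\dr_-P$ with equally many 1-handles and
2-handles. So the last factor is a non-zero determinant over $\Z[u^{\pm1}]$,
and its Mahler measure is non-negative. The first factor has Mahler measure
$|Q|\lambda(H\cap G')$. By (\ref{cut2}) and (\ref{boyd}),
$$ \lim_{K\to\infty}m(\tau(M;\rho,\theta+K\eta))\geq
|Q|\,\lambda(H\cap G')+m\big(\det(1-t\,i_-^{-1}i_+)\big)~. $$
The last term is non-negative by (\ref{jensen}).
\end{proof}

\paragraph{The volume of $M(k)$.}

\begin{lemma}\label{lm:vol}
$\vol(M(k))\leq kv+o(k)$.
\end{lemma}

\begin{proof}
We use the simplicial volume, with the $\ell^1$-norm scaled so that it equals
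the volume for hyperbolic manifolds. Let $E(k)$ be the exterior in $M(k)$ of
the curve $\dr\Sigma\times\{1/2\}$. Dehn filling does not increase the
simplicial volume, so it is enough to bound that of $E(k)$ relative to its
boundary. All chains below are real, and taken relative to the boundary.

Let $\Sigma\times\R$ be the infinite cyclic cover of the mapping torus of $f$,
with deck transformation $\sigma$. Then $E(k)$ is the union of
$\Sigma\times[0,k]$ and of a manifold $E'$ independent of $k$. Take a
fundamental cycle of the mapping torus of norm at most $v+\epsilon$, and lift
it to a finite chain $c$. We have $\dr c=(\sigma-1)z$, where $z$ is a cycle
representing $[\Sigma]$. Write $z=z_0+\dr c'$, with $z_0$ supported in
$\Sigma\times\{0\}$. The chain
$$ c+\sigma c+\cdots+\sigma^{k-1}c+c'-\sigma^kc' $$
has boundary $\sigma^kz_0-z_0$. Retract it to $\Sigma\times[0,k]$, and add a
fixed chain in $E'$ with the opposite boundary. The result is a fundamental
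cycle of $E(k)$ of norm at most $k(v+\epsilon)+C$, where $C$ depends on
$\epsilon$ but not on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:sharp}]
Lemma \ref{lm:isol}, Proposition \ref{pr:tower} and (\ref{kappa}) give the
tower, and Lemma \ref{lm:vol} gives the bound on the volume. For the last
statement, divide by $\vol(M(k))$ and take $k$ large.
\end{proof}

\section{Arbitrary closed hyperbolic manifolds}

We now prove Theorem \ref{tm:all}. The role of the handlebody $N$ will be
played by a horseshoe of a pseudo-Anosov flow. By Theorem \ref{tm:AW}(2) we may
suppose that $M$ is fibered, with $b_1(M)\geq2$. Let $\theta$ be the class of
the fibration. We call {\it height} the function $\HH^3\to\R$ which lifts the
fibration. It is Lipschitz.

\paragraph{Closed orbits.}

We recall some standard facts on the suspension flow, see
\cite{FLP,Fried,Liu2}. A non-trivial element of $G$ translates at most one flow
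line in $\HH^3$. A Markov partition gives a finite, strongly connected directed
graph $\Phi$ with a map to $M$, such that the height increases by $1$ along
each lifted edge. By a {\it cycle} we mean a closed directed path, not
necessarily simple. Each cycle codes a closed orbit, to which it is freely
homotopic. The coding is onto, and a periodic point has a bounded number of
codes. It is bijective except over finitely many primitive orbits and their
multiples. Each edge carries a sign, and the index of a non-exceptional closed
orbit is minus the product of the signs along its cycle. All this lifts to the
covers of $M$. Directed paths in $\HH^3$ are uniform quasi-geodesics, because
the height is Lipschitz.

For power series with constant term $1$, write $P\approx P'$ if $\log(P/P')$
converges in the open unit disk. If both are rational functions, Jensen's
formula then gives $m(P)=m(P')$. Let $\alpha$ be an integral class in the
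interior of the fibered cone. Let $A_\alpha(u)$ be the signed adjacency matrix
of $\Phi$, twisted by $(\rho,\alpha)$. The twisted Lefschetz formula reads
\begin{equation}\label{lef}
\tau(M;\rho,\alpha)=\exp\sum_\gamma\frac{{\rm ind}(\gamma)}{{\rm mult}(\gamma)}
\tr\rho(\gamma)\,u^{\alpha(\gamma)}\approx\det(1-A_\alpha(u))~.
\end{equation}
The sum is over all closed orbits, and ${\rm mult}(\gamma)$ is the number of
times that $\gamma$ covers a primitive orbit. The second relation holds because
$\log\det(1-A_\alpha)$ is the analogous sum over cycles, and the exceptional
orbits contribute series with bounded coefficients.

\paragraph{A horseshoe.}

For a subgroup $H\subset G$, let $\Phi_H$ be the lift of $\Phi$ to $\HH^3/H$.

\begin{lemma}\label{lm:horse}
For every $s\geq2$ there are cycles $g_1,\dots,g_s$ of $\Phi$, based at the
same vertex, with the same length $\ell$ and with sign $+1$, which freely
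generate a quasiconvex subgroup $H$. They can be chosen so that the conjugacy
classes of $H$ represented by cycles of $\Phi_H$ are exactly those of the
positive words in the $g_i$.
\end{lemma}

\begin{proof}
Choose cycles $a_1,\dots,a_s$ at a common vertex which code distinct primitive
orbits. Their axes in $\HH^3$ have distinct endpoints. Let $g_i$ be an even
power of $a_i$, all of the same length $\ell$. For $\ell$ large, the paths
traced by the reduced words in the $g_i$ are quasi-geodesics, with constants
independent of $\ell$. So $H$ is free on the $g_i$, and quasiconvex.

Positive words are represented by cycles. Suppose that a cyclically reduced
word $h$ contains a letter $g_i^{-1}$. The height then drops by $\ell$ along a
segment of the bi-infinite path traced by $h$. A directed path translated
forward by $h$ would follow this path at uniformly bounded distance, in the
same direction, and with increasing height. This is impossible for $\ell$
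large.
\end{proof}

\paragraph{Surfaces crossed by the flow.}

Since $b_1\geq2$, a positive multiple of $\theta$ is a sum of integral classes
on the boundary of the fibered cone. Take norm-minimizing surfaces for these
classes, and let $S_1,\dots,S_r$ be the list of all their components. The $S_i$
are calibrated, and their classes are again on the boundary of the cone. They
are thus incompressible, non-separating and not fibers, hence quasi-Fuchsian by
the theorem of Thurston and Bonahon (see \cite{Canary}).

We call {\it walls} the lifts of the $S_i$ to $\HH^3$. Walls are cooriented,
separate $\HH^3$, and are uniformly quasiconvex. A ball of given radius meets a
bounded number of them. The walls over $S_i$ are the edges of an oriented
Bass--Serre tree $T_i$.

\begin{lemma}\label{lm:positive}
If $g\in G$ is represented by a cycle and acts on $T_i$ with an axis, then all
the edges of this axis point forward.
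\end{lemma}

\begin{proof}
Suppose that an edge $e$ points backward. The other edges of a fundamental
segment of the axis are of the form $he$, with
$h\notin\langle g\rangle\Stab(e)$. This double coset is closed in the profinite
topology. So there is a finite index subgroup containing $g$ under which none
of these edges is equivalent to $e$. In the corresponding cover, $e$ defines a
calibrated surface whose intersection number with the closed orbit $g$ is $-1$.
This contradicts the fact that its class lies in the closed fibered cone.
\end{proof}

\begin{lemma}\label{lm:walls}
Let $H$ be as in Lemma \ref{lm:horse}. There is a finite index subgroup
$G_0\subset G$ in which $H$ is malnormal, a class $\eta\in H^1(G_0;\Z)$, and a
set $V$ of vertices of $\Phi_{G_0}$, such that:
\begin{enumerate}
\item $\eta$ is non-negative on all cycles of $\Phi_{G_0}$;
\item the projection is a bijection from the cycles of $\Phi_H$ to the cycles
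  of $\Phi_{G_0}$ which meet $V$ and on which $\eta$ vanishes, and all the
  vertices of these cycles are in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C\subset\HH^3$ be the convex hull of the limit set of $H$, and let $C_R$
be its closed $R$-neighborhood. By the stability of quasi-geodesics we can fix
$R_0$ with two properties. Every bi-infinite directed path invariant under a
non-trivial element of $H$ lies in $C_{R_0}$. And the directed paths with no
vertex in $C_{R_0}$ have nearest point projections to $C$ of uniformly bounded
diameter.

Let $R_1$ be much larger than $R_0$. Let $U=C_{R_1+b}$, where $b$ bounds the
lengths of the edges. Let $\cP$ be the set of walls which meet $U$ but not $C$.
It is finite modulo $H$.

Consider a bi-infinite directed path $\gamma$, translated forward by some
$g\in G$, with a vertex in $C_{R_0}$ and a vertex outside $C_{R_1}$. We claim
that, in one of the trees $T_i$, $g$ has an axis containing a wall of $\cP$.

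Choose a subpath $\gamma_0$ between a vertex $p\in C_{R_0}$ and a vertex
$p'\notin C_{R_1}$, with all its other vertices in $C_{R_1}\setminus C_{R_0}$.
The classes of the $S_i$ add up to a positive multiple of $\theta$. So the
number of walls separating $p$ from $p'$ is at least the number of edges of
$\gamma_0$ minus a constant, and it tends to infinity with $R_1$. Each of these
walls meets $\gamma_0$. If it also meets $\gamma\setminus\gamma_0$, then by
quasiconvexity it passes within a bounded distance of $p$ or of $p'$. If it
meets $C$, it passes within a bounded distance of the projection of $\gamma_0$
to $C$, hence of $p$. These bounds do not depend on $R_1$ or on $\gamma$, so
they exclude a bounded number of walls.

For $R_1$ large there is thus a wall $e\in\cP$ which separates the two rays of
$\gamma\setminus\gamma_0$. Let $x$ be the vertex of the corresponding tree
determined by $p$. Then $e$ separates the $g^jx$ with $j\gg0$ from those with
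$j\ll0$. Suppose that $g$ fixes a vertex $o$. Then $e$ lies on $[o,g^jx]$ for
two consecutive values of $j$, at the same distance from $o$. So $g$ fixes $e$
and preserves its two sides, a contradiction. Hence $g$ has an axis, and $e$
separates its two ends. This proves the claim.

We now choose a finite index subgroup $G_0\supset H$ such that
\begin{itemize}
\item $gU\cap U=\emptyset$ for all $g\in G_0\setminus H$;
\item no $G_0$-translate of a wall of $\cP$ meets $C$.
\end{itemize}
The first condition excludes finitely many double cosets $HgH$. The second
excludes finitely many double cosets $Hg\Stab(e)$, for each of finitely many
walls $e$. None of them contains $1$, so by Theorem \ref{tm:AW}(1) they all
miss some finite index normal subgroup. We take for $G_0$ the product of $H$
with this subgroup. By the first condition $H$ is malnormal in $G_0$.

The walls of $\cP$ project to finitely many calibrated surfaces in $\HH^3/G_0$.
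Let $\eta$ be the sum of their classes. It is non-negative on cycles, and it
vanishes on $H$ by the second condition. Let $V$ be the image of the set of
vertices in $C_{R_0}$. The cycles of $\Phi_H$ lie in $C_{R_0}/H$, and $U/H$
embeds in $\HH^3/G_0$. So they project injectively to cycles on which $\eta$
vanishes, with all vertices in $V$.

Conversely, take a cycle which meets $V$ and on which $\eta$ vanishes. Lift it
to a path $\gamma$ with a vertex in $C_{R_0}$, translated by $g\in G_0$. If
$\gamma$ had a vertex outside $C_{R_1}$, the claim and Lemma \ref{lm:positive}
would give $\eta(g)>0$. So $\gamma\subset U$, and $g\in H$ by the first
condition.
\end{proof}

\paragraph{The horseshoe is isolated.}

\begin{proof}[Proof of Theorem \ref{tm:all}]
Set $y=g_1^{-1}$ and $x_i=g_1^{-1}g_i$ for $2\leq i\leq s$. Then
$H=F*\langle y\rangle$, with $F$ free on the $x_i$. We use section 4 with $n=1$
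and $J=1+x_2+\cdots+x_s$. Counting trivial words gives
$$ \tr_F(J^*J)=s~,\qquad \tr_F((J^*J)^2)=2s^2-s~. $$
By the Paley--Zygmund inequality, the spectral measure of $J^*J$ gives mass at
least $1/8$ to $[s/2,\infty)$. So
$\kappa(J)\geq\frac1{16}\log(1+s/2)-\frac12\log(2e)$. We fix $s$ so large that
$\kappa(J)>0$. By Proposition \ref{pr:tower}, it remains to show that $(H,J)$
is isolated in $M_0=\HH^3/G_0$.

Let $Q=G_0/G'$ be a finite quotient. Since $\eta$ is non-negative on cycles, it
is represented on $\Phi_{G_0}$ by a non-negative integer cocycle $(\eta_e)$.
Let $A(u,t)$ be the signed adjacency matrix of $\Phi_{G_0}$, twisted by $\rho$,
with weight $ut^{\eta_e}$ on the edge $e$. For $K\geq0$ the class
$\theta+K\eta$ is in the interior of the fibered cone. By (\ref{lef}),
(\ref{boyd}) and (\ref{jensen}),
$$ \lim_{K\to\infty}m(\tau(M_0;\rho,\theta+K\eta))=m\big(\det(1-A(u,t))\big)
\geq m\big(\det(1-A(u,0))\big)~. $$

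The last determinant is a product of integer polynomials, one for each strongly
connected component of the subgraph $\{\eta_e=0\}$. Its Mahler measure is thus
at least that of the product $D(u)$ over the components which meet $V$. By
Lemma \ref{lm:walls}, the cycles of these components are exactly the cycles of
$\Phi_H$. Recall that an element of $H$ translates at most one flow line. So,
by Lemma \ref{lm:horse}, and apart from those over finitely many primitive
orbits, these cycles correspond bijectively to the conjugacy classes of
positive words $h$, with the same multiplicities and with sign $+1$. Therefore
$$ D(u)\approx\exp\Big(-\sum_h\frac{\tr\rho(h)}{{\rm mult}(h)}\,u^{\theta(h)}\Big)
=\det\Big(1-u^\ell\sum_i\rho(g_i)\Big)=\pm\det\big(\rho(y)-u^\ell\rho(J)\big)~. $$
It follows that $m(D)=|Q|\,\lambda(H\cap G')$, which is what we needed.
\end{proof}

\end{document}
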